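\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Products of extension domains:\\ higher orders and endpoint exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the class of $W^{k,p}$-extension domains is closed under Cartesian products if and only if $p<\infty$ or $k=1$. This answers a question of Koskela and Zhu, who treated $k=1$, $p>1$. The main step for $p=1$ is to prove that every $W^{k,1}$-extension domain in $\R^n$ admits a bounded linear extension operator.
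\end{abstract}

\section{Introduction}

For a domain $\Omega\subset\R^n$, an integer $k\ge1$ and $1\le p\le\infty$, the Sobolev space $W^{k,p}(\Omega)$ consists of the functions whose distributional derivatives of order at most $k$ lie in $L^p(\Omega)$. Its norm is
\[
\|u\|_{W^{k,p}(\Omega)}:=\sum_{|\alpha|\le k}\|D^\alpha u\|_{L^p(\Omega)}.
\]
We call $\Omega$ a $W^{k,p}$-extension domain if each $u\in W^{k,p}(\Omega)$ is the restriction of some $v\in W^{k,p}(\R^n)$ with $\|v\|_{W^{k,p}(\R^n)}\le C\|u\|_{W^{k,p}(\Omega)}$, where $C$ does not depend on $u$. The map $u\mapsto v$ is not required to be linear. Lipschitz domains \cite{Stein} and, more generally, $(\epsilon,\delta)$-domains \cite{Jones} have this property for all $k$ and $p$.

Koskela and Zhu \cite{KZ} proved that, for $1<p\le\infty$, a product of two domains is a $W^{1,p}$-extension domain exactly when both factors are. They noted that the passage from the product to the factors works for every order, and asked whether the other implication holds for $k\ge2$. Their theorem also leaves out $p=1$. We settle all the remaining cases.

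\begin{thm}\label{main}
Let $k\ge1$ and $1\le p<\infty$, and let $\Omega_1\subset\R^n$ and $\Omega_2\subset\R^m$ be domains. Then $\Omega_1\times\Omega_2$ is a $W^{k,p}$-extension domain if and only if both $\Omega_1$ and $\Omega_2$ are $W^{k,p}$-extension domains.
\end{thm}

\begin{thm}\label{counter}
There are bounded domains $\Omega_1,\Omega_2\subset\R^2$ such that, for every $k\ge2$, both are $W^{k,\infty}$-extension domains but $\Omega_1\times\Omega_2$ is not.
\end{thm}

For $1<p<\infty$, Theorem \ref{main} follows quickly from known tools. Shvartsman's extension operator \cite{Shvar}, which applies by a result of Haj\l asz, Koskela and Tuominen \cite{HKT}, is linear and bounded on both $L^p$ and $W^{k,p}$. Applying it in each variable, as in \cite{KZ}, controls the pure derivatives, and singular integrals then control the mixed ones. For products of Lipschitz domains this last observation appears in \cite{YZ}.

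Neither tool is available for $p=1$. Mixed derivatives are not controlled by pure ones in $L^1$, by Ornstein's theorem \cite{Orn}. Moreover, the existence of a linear extension operator, proved in \cite{HKT} for $1<p<\infty$, was left open there for $p=1$. Beyond the classical examples, it was obtained for $k=1$ by Koskela, Rajala and Zhang \cite{KRZ} for bounded simply connected planar extension domains; see also \cite{GR} for fat Sierpi\'nski carpets. We prove it in general.

\begin{thm}\label{linear}
Let $k\ge1$ and let $\Omega\subset\R^n$ be a $W^{k,1}$-extension domain. Then there is a linear extension operator which is bounded from $W^{k,1}(\Omega)$ to $W^{k,1}(\R^n)$, and from $L^q(\Omega)$ to $L^q(\R^n)$ for all $1\le q\le\infty$.
\end{thm}

For simultaneous Sobolev and Lebesgue bounds when $p>1$, see also \cite{FKM}. Our operator is Shvartsman's, with a careful choice of the sets over which one averages. The maximal theorem is replaced by a packing estimate, Proposition \ref{packing}. Its proof begins with a telescoping argument in the spirit of quantitative differentiation \cite{CKN}, which shows that $\nabla^kv$ is at most scales either spread out or nearly one-dimensional; compare Alberti's rank one theorem \cite{Alb}. The extension property is then used to prevent the one-dimensional part from running close to the complement of $\Omega$ at too many scales.

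Quasiconvex domains are $W^{k,\infty}$-extension domains \cite{Whitney}, and quasiconvexity passes to products. So Theorem \ref{counter} requires a $W^{k,\infty}$-extension domain that is not quasiconvex. The existence of such domains was discovered by Zobin \cite{Zobin}. We need one in which quasiconvexity is violated by test functions that are smooth up to the boundary, and we construct it in Section \ref{sec:counter}.

\section{Preliminaries}

\subsection{Definitions and preliminary results}

Positive constants $C,c$ may change from line to line and never depend on the functions under consideration. Balls are open and Euclidean, $N(A,t)$ is the open $t$-neighbourhood of $A$, and $\|\cdot\|_1$ is the $L^1$-norm on the whole space. We regard $\nabla^kv$ as a symmetric tensor with the Euclidean norm, and $\mathcal P$ denotes the polynomials of degree at most $k-1$. A number is \emph{dyadic} if it is an integer power of $2$. Sums over $r$ run over the dyadic $r\le1$.

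Until the end of Section \ref{sec:linear}, $\Omega\subset\R^n$ is a $W^{k,p}$-extension domain with $p<\infty$, $S:=\overline\Omega$ and $d(x):=\dist(x,S)$. The following is Theorem 2 in \cite{HKT}.

\begin{thm}\label{density}
There is $c_0>0$ such that $|\Omega\cap B(x,r)|\ge c_0r^n$ for all $x\in S$ and $0<r\le1$. In particular, $|S\setminus\Omega|=0$.
\end{thm}

Let $H$ be a measurable subset of a ball $B$ with $|H|\ge c|B|$. The Remez inequality of \cite{BG} states that $\sup_B|P|\le C\sup_H|P|$ for polynomials $P$ of bounded degree. Applied to the part of $H$ where $|P|$ is at most its median, it gives
\begin{equation}\label{remez}
|B|\sup_B|P|\le C\|P\|_{L^{1,\infty}(H)}\le C\|P\|_{L^1(H)}.
\end{equation}
We also use freely the Poincar\'e inequality on convex sets and the interpolation inequality $\ell^{j-k}\|\nabla^jv\|_{L^p}\le C(\ell^{-k}\|v\|_{L^p}+\|\nabla^kv\|_{L^p})$, $0\le j\le k$, $\ell>0$, on the whole space.

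Fix a smooth radial probability density $\rho$ that is positive exactly on $B(0,1/2)$, and let $\rho_t(x):=t^{-n}\rho(x/t)$. For dyadic $s<t$ set
\[
\varphi_s:=\rho_s*\rho_{s/2}*\rho_{s/4}*\cdots,\qquad \rho_{t,s}:=\rho_t*\rho_{t/2}*\cdots*\rho_{2s}.
\]
Then $\varphi_t=\rho_{t,s}*\varphi_s$, and both $\varphi_t$ and $\rho_{t,s}$ vanish outside $B(0,t)$. By Chebyshev's inequality, $\rho_{t/2}*\cdots*\rho_{2s}$ gives mass at least $1/4$ to $B(0,t/3)$. Hence
\begin{equation}\label{kernel}
\rho_{t,s}\ge ct^{-n}\quad\text{on }B(0,t/8).
\end{equation}

For $v\in W^{k,1}(\R^n)$ we always write $M:=\nabla^kv$ and $M_s:=\varphi_s*M$. The function $\rho_{t,s}*|M_s|-|M_t|$ is nonnegative and has integral $\|M_s\|_1-\|M_t\|_1$. Therefore
\begin{equation}\label{compare}
\int_A|M_t|\le\int_{N(A,t)}|M_s|,\qquad
\int_A|M_s|\le\int_{N(A,t)}|M_t|+\|M_s\|_1-\|M_t\|_1.
\end{equation}
By telescoping, for dyadic $\sigma\le\sigma'$,
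\begin{equation}\label{telescope}
\sum_r\big(\|M_{\sigma r}\|_1-\|M_{\sigma'r}\|_1\big)\le\log_2(\sigma'/\sigma)\,\|M\|_1.
\end{equation}

\begin{defn}
A family $(G_r)$ of subsets of $\R^n$, indexed by the dyadic $r\le1$, is summable if there are $C$ and a dyadic $\epsilon\le1$ such that
\[
\sum_r\int_{N(G_r,2\epsilon r)}|M_{\epsilon r}|\le C\|M\|_1\quad\text{for all }v\in W^{k,1}(\R^n).
\]
\end{defn}

In that case \eqref{compare} and \eqref{telescope} give, for all dyadic $\sigma\le\epsilon$,
\begin{equation}\label{finer}
\sum_r\int_{N(G_r,\epsilon r)}|M_{\sigma r}|\le\big(C+\log_2(\epsilon/\sigma)\big)\|M\|_1.
\end{equation}
Thus $\epsilon$ may be decreased. Summability is preserved by finite unions, by a shift of the index, and by changing finitely many of the sets.

We measure oscillation by
\[
\omega_r(v;U):=\inf_{P\in\mathcal P}\sum_{j<k}r^{j-k}\int_U|\nabla^j(v-P)|.
\]

\begin{lem}\label{osc}
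Let $U$ be an open convex set of diameter at most $r/c$ that contains a ball of radius $cr$. For dyadic $s\le r$,
\[
\omega_r(v;U)\le C\sum_{l\ge0}2^{-l}\int_{N(U,s)}|M_{2^{-l}s}|,\qquad C=C(n,k,c).
\]
\end{lem}

\begin{proof}
Let $f:=\nabla^{k-1}v$. The Poincar\'e inequality gives
\[
\omega_r(v;U)\le\frac Cr\int_U|f-f_U|\le C\int_U|M_s|+\frac Cr\int_U|f-\varphi_s*f|.
\]
Since $\varphi_t=\rho_t*\varphi_{t/2}$, we have $\int_U|\varphi_t*f-\varphi_{t/2}*f|\le t\int_{N(U,t)}|M_{t/2}|$. Sum over dyadic $t\le s$.
\end{proof}

The next lemma will be used twice to remove the overlap between cutoff functions of different scales.

\begin{lem}\label{overlap}
For every $A\ge1$ there is $\delta>0$ with the following property. Let $\Psi_\alpha:\R^n\to[0,1]$ be finitely many functions, where $\Psi_\alpha$ is $A/r_\alpha$-Lipschitz and vanishes outside $B_\alpha=B(x_\alpha,Ar_\alpha)$. Suppose that distinct indices with $r_\alpha=r_\beta$ have disjoint balls, and that $r_\beta<r_\alpha$ implies $r_\beta\le\delta r_\alpha$. Then there are numbers $c_{\alpha\beta}$, equal to zero unless $r_\beta<r_\alpha$, such that
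\[
\sum_\alpha|c_{\alpha\beta}|\le2\ \text{ for all }\beta,\qquad
\sum_\alpha\Big|\Psi_\alpha-\sum_\beta c_{\alpha\beta}\Psi_\beta\Big|\le2\ \text{ on }\R^n.
\]
\end{lem}

\begin{proof}
Take $\delta=1/(4A^2)$. Let $t_1>t_2>\cdots$ be the values of the $r_\alpha$, and let $e_\alpha$ be the unit vectors of $\ell^1$. Define $\ell^1$-valued functions by $\Phi_0:=0$ and
\[
\Phi_j:=\Phi_{j-1}+\sum_{r_\beta=t_j}\big(e_\beta-\Phi_{j-1}(x_\beta)\big)\Psi_\beta .
\]
We claim that $\|\Phi_j\|\le2$ and that $\Phi_j$ is $4A/t_j$-Lipschitz. Assume this for $j-1$. If $r_\beta=t_j$, then on $B_\beta$ we have $\|\Phi_{j-1}-\Phi_{j-1}(x_\beta)\|\le1$ and
\[
\Phi_j=(1-\Psi_\beta)\Phi_{j-1}+\Psi_\beta\big(e_\beta+\Phi_{j-1}-\Phi_{j-1}(x_\beta)\big).
\]
So $\|\Phi_j\|\le2$. The Lipschitz constant of $\Phi_j$ is at most $4A/t_{j-1}+3A/t_j\le4A/t_j$. Now let $c_{\alpha\beta}$ be the $\alpha$-th coordinate of $\Phi_{j-1}(x_\beta)$, where $r_\beta=t_j$. The $\alpha$-th coordinate of the last $\Phi_j$ is $\Psi_\alpha-\sum_\beta c_{\alpha\beta}\Psi_\beta$.
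\end{proof}

\subsection{Whitney type extension}\label{sec:whitney}

We recall the construction of \cite{Shvar} in the form that we need. Take a Whitney decomposition of $\R^n\setminus S$ into dyadic cubes $Q$, with centres $x_Q$, side lengths $\ell_Q$ and $\diam Q\le\dist(Q,S)\le4\diam Q$. Let $\{\phi_Q\}$ be the associated partition of unity \cite[Chapter VI]{Stein}. Write $Q'\sim Q$ if the cubes touch or coincide. In this case $\ell_Q/4\le\ell_{Q'}\le4\ell_Q$, and in all other cases $\phi_{Q'}=0$ on $Q$. Let $a_Q\in S$ be a point nearest to $x_Q$. Fix $A_0=A_0(n)\geq 1$ so that
\[
D_Q:=B(x_Q,A_0\ell_Q)\supset B\big(x_{Q'},d(x_{Q'})+3\ell_{Q'}\big)\quad\text{whenever }Q'\sim Q.
\]

Fix $0<\ell_0\le1$ and call $Q$ \emph{small} if $\ell_Q\le\ell_0$. For each small $Q$ choose a point $b_Q\in S\cap B(a_Q,\ell_Q)$. For a small $\varepsilon>0$ put
\[
B_Q:=B(b_Q,\varepsilon\ell_Q),\qquad
H_Q:=(\Omega\cap B_Q)\setminus\bigcup\{2B_{Q'}:\ell_{Q'}\le\varepsilon\ell_Q\}.
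\]
If one of these balls $2B_{Q'}$ meets $B_Q$, then $Q'\subset B(b_Q,C\varepsilon\ell_Q)$. So we have removed a set of measure at most $C\varepsilon^{2n}\ell_Q^n$, and $|H_Q|\ge\frac{c_0}2(\varepsilon\ell_Q)^n$ once $\varepsilon\le\varepsilon(n,c_0)$. The ``quasi-cubes'' $H_Q$ have bounded overlap, because two of them can meet only if their cubes have comparable sizes.

Let $P_Qu\in\mathcal P$ be defined by $\int_{H_Q}(u-P_Qu)P=0$ for all $P\in\mathcal P$. If $Q$ is not small, put $P_Qu:=0$. For small $Q$, \eqref{remez} gives
\begin{equation}\label{proj}
\begin{gathered}
\sup_{D_Q}|P_Qu|\le C\ell_Q^{-n}\int_{H_Q}|u|,\\
\sum_{j<k}\ell_Q^{j-k}\int_{2B_Q}|\nabla^j(v-P_Qv)|\le C\omega_{\ell_Q}(v;2B_Q).
\end{gathered}
\end{equation}
Define $Eu:=u$ on $\Omega$ and $Eu:=\sum_Q\phi_QP_Qu$ on $\R^n\setminus S$. For a function $v$ on $\R^n$, $Ev$ means $E(v|_\Omega)$.

\begin{lem}\label{whitney}
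The operator $E$ is bounded from $L^q(\Omega)$ to $L^q(\R^n)$ for $1\le q\le\infty$. If $p>1$, it is bounded from $W^{k,p}(\Omega)$ to $W^{k,p}(\R^n)$. The same is true for $p=1$, provided that
\begin{equation}\label{goal}
\sum_{Q}\sum_{Q'\sim Q}\ell_Q^{-k}\|P_Qv-P_{Q'}v\|_{L^1(Q)}\le C\|v\|_{W^{k,1}(\R^n)}\quad\text{for all }v\in W^{k,1}(\R^n).
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from \eqref{proj} and the bounded overlap of the $H_Q$. Let $v\in C_c^\infty(\R^n)$. Taylor's formula gives $|\nabla^j(Ev-v)|\le C(v)d^{k-j}$ off $S$ for $j\le k$. Hence $Ev$ is a compactly supported $C^{k-1,1}$ function, and $\nabla^kEv=\nabla^kv$ a.e.\ on $S$. On $Q$ we have
\[
|\nabla^kEv|\le C\ell_Q^{-k}\sum_{Q'\sim Q}\sup_Q|P_Qv-P_{Q'}v|.
\]
The pairs in which one cube is not small contribute at most $C\|v\|_{L^p}$ to the $L^p$-norm. For the other pairs, \eqref{proj} and the Poincar\'e inequality bound the corresponding term by $C$ times the mean of $|\nabla^kv|$ over $D_Q$. So $\|Ev\|_{W^{k,p}(\R^n)}\le C\|v\|_{W^{k,p}(\R^n)}$, by the maximal theorem if $p>1$ and by \eqref{goal} if $p=1$. By density and the $L^p$ bound, this holds for all $v\in W^{k,p}(\R^n)$. Finally, $Eu=Ev$ for every extension $v$ of $u$.
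\end{proof}

\section{Proof of Theorem \ref{linear}}\label{sec:linear}

In this section $p=1$. We first prove a criterion for summability, and then use it to choose the points $b_Q$ so that \eqref{goal} holds.

\subsection{A packing estimate}

\begin{defn}\label{adm}
Let $K\ge4$ and $\Lambda\ge1$. A point $x$ is $(K,\Lambda)$-admissible at scale $r$ if $d(x)\le\Lambda r$ and every hyperplane through $x$ has one of the following properties.

$(a)$ It contains a point $z\in B(x,\Lambda r)$ with $d(z)\ge r/\Lambda$.

$(b)$ For one of its unit normals $e$ there is $a\in S\cap B(x,\Lambda r)$ such that $h:=(a-x)\cdot e\ge r/\Lambda$ and $(z-x)\cdot e\le2h$ for all $z\in S\cap B(a,Kh)$.
\end{defn}

Thus the hyperplane either passes well inside the complement of $S$, or cuts a thin cap off $S$.

\begin{prop}\label{packing}
There is $K=K(\Omega,k)$ such that, for every $\Lambda$, the sets $G_r$ of points that are $(K,\Lambda)$-admissible at scale $r$ form a summable family.
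\end{prop}

\begin{proof}
Here $C$ depends only on $\Omega$ and $k$, while $C_1$ may also depend on $K$ and $\Lambda$. Put $R:=4K\Lambda$ and fix a dyadic $\tau\le K^{-n}/(100\Lambda)$ depending only on $n,K,\Lambda$. The dyadic number $\kappa$ will be small in terms of the constants $C_1$. We may assume that $r\le1/\Lambda$. Choose a maximal $\tau r$-separated subset of each $G_r$, and consider the pairs $(x,r)$ with $x$ in this subset. It suffices to bound the sum over all pairs of
\begin{equation}\label{target}
\int_{B(x,2\tau r)}|M_{\kappa\tau r}|
\end{equation}
by a constant times $\|M\|_1$. There are four steps. If $n=1$, the variable $z'$ below is absent.

\textbf{Step 1}: We attach a tensor and an error term to each pair. Fix a dyadic $T\ge32R$ and let
\[
\mathcal E_r:=\sum_{s\le r\ \mathrm{dyadic}}\frac sr\big(\rho_{Tr,s}*|M_s|-|M_{Tr}|\big)\ge0.
\]
By \eqref{telescope}, $\sum_r\|\mathcal E_r\|_1\le C_1\|M\|_1$. Choose $y\in B(x,r)$ where $\mathcal E_r$ is at most its mean over $B(x,r)$, and a symmetric tensor $\xi$ with $|\xi|=1$ and $\xi\cdot M_{Tr}(y)=|M_{Tr}(y)|$. Then the bracket above, evaluated at $y$, equals $\rho_{Tr,s}*(|M_s|-\xi\cdot M_s)(y)$. Put
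\[
\Delta_s:=\int_{B(x,3Rr)}\big(|M_s|-\xi\cdot M_s\big),\qquad
\pi:=\sum_{s\le r}\frac sr\Delta_s+\int_{B(x,3Rr)\cap\{d\ge r/(2\Lambda)\}}|M|.
\]
By \eqref{kernel}, the first term of $\pi$ is at most $C_1\int_{B(x,r)}\mathcal E_r$. The sets in the second term have bounded overlap, since $d$ is comparable to $r$ on them. Thus
\begin{equation}\label{sumpi}
\sum_{(x,r)}\pi(x,r)\le C_1\|M\|_1.
\end{equation}

In Steps 2 and 3 the pair is fixed. Replacing $v$ by $r^{n-k}v(x+r\,\cdot)$, and $\Omega$ accordingly, we assume that $x=0$ and $r=1$.

\textbf{Step 2}: We show that either \eqref{target} is controlled by $\pi$, or $M$ is nearly one-dimensional along a hyperplane of type $(b)$.

For $\eta\in\R^n$ let $\xi(\eta)$ be the contraction of $\xi$ with $\eta$ in one index. The quadratic form $|\xi(\eta)|^2$ has trace $1$. Let $e$ be a unit eigenvector for its largest eigenvalue; the other eigenvalues are at most $1/2$. Write $z=(z',t)$ with $t=z\cdot e$. If the hyperplane $e^\perp$ does not satisfy $(a)$, we orient $e$ as in $(b)$. We distinguish
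\[
\text{Case I: } 1-|\xi(e)|^2\le\kappa^2,\qquad\qquad\text{Case II: } 1-|\xi(e)|^2>\kappa^2.
\]
In Case I the symmetry of $\xi$ gives $|\xi-\gamma e^{\otimes k}|\le C\kappa$ for some $\gamma$ with $1/2\le|\gamma|\le1$.

Let $t_0:=2\tau$ in Case I and $t_0:=R$ in Case II. For $i\ge0$ put $\tau_i:=(1-2^{-i})\tau$, $s_i:=\kappa\tau2^{-i}$ and
\[
Z_i:=\{|z'|<R+\tau_i,\ |t|<t_0+\tau_i\}\subset B(0,2R),\qquad Y_i:=\int_{Z_i}|M_{s_i}|.
\]
The $Y_i$ are bounded, so we can fix $i$ maximizing $2^{-3i}Y_i$. Write $Y:=Y_i$, $s:=s_i$ and $\lambda:=2^{-3i}$. Then \eqref{target} is at most $Y_0\le\lambda Y$, and $Y_{i+1}\le8Y$. The pairs with $\pi\ge\kappa^4s^3Y=\kappa^7\tau^3\lambda Y$ are taken care of by \eqref{sumpi}. We call the other pairs \emph{critical} and assume from now on that our pair is critical. Then
\begin{equation}\label{critical}
\pi<\kappa^4Y,\qquad\sum_{l\ge0}2^{-l}\Delta_{2^{-l}s}\le\kappa^4s^2Y.
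\end{equation}

Let $g:=\tau2^{-i-2}$, so that $s=4\kappa g$. Define $Z$ like $Z_i$, with $\tau_i+g$ in place of $\tau_i$. Then $N(Z,g)\subset Z_{i+1}$. With $\delta_0$ the Dirac mass, set
\[
\tilde v:=v-(\delta_0-\varphi_s)^{*k}*v,\qquad\tilde M:=\nabla^k\tilde v=\nu*M_s=\nu*\rho_s*M_{s/2}.
\]
Here $\nu:=\sum_{j<k}(\delta_0-\varphi_s)^{*j}$ has integral $1$, total variation at most $2^k$, and support in $B(0,ks)$.

If $N(A,s)\subset Z_{i+1}$ and $s'\le s$ is dyadic, then $\int_A|M_{s'}|\le\Delta_{s'}+Y_{i+1}$. For $s'\ge s/2$ this follows from \eqref{compare}. For $s'<s/2$ it follows from
\[
\rho_{s/2,s'}*|M_{s'}|=\rho_{s/2,s'}*(|M_{s'}|-\xi\cdot M_{s'})+\xi\cdot M_{s/2}.
\]
Convolution with $(\delta_0-\varphi_s)^{*k}$ annihilates $\mathcal P$. So Lemma \ref{osc}, applied on a boundedly overlapping family of balls of radius $(k+1)s$, and \eqref{critical} give
\begin{equation}\label{rough}
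\int_Z|\nabla^{k-j}(v-\tilde v)|\le Cs^jY\quad(1\le j\le k),\qquad\int_Z|\tilde M|\le CY.
\end{equation}

For a tensor $F$ let $F^\perp:=F-(\xi\cdot F)\xi$. Then $|F^\perp|^2\le2|F|(|F|-\xi\cdot F)$, and hence
\[
\int_{Z_{i+1}}|M_{s/2}^\perp|\le(2Y_{i+1}\Delta_{s/2})^{1/2}\le C\kappa^2sY.
\]
Consequently,
\begin{equation}\label{perp}
\int_Z\big(|\tilde M^\perp|+|\nabla\tilde M^\perp|\big)\le C\kappa^2Y.
\end{equation}
Put $\mu:=\xi\cdot\tilde M$. As $\tilde M$ is a $k$-th gradient, for every string $\beta$ of $k-1$ indices we have
\[
\xi_{j\beta}\,\partial_l\mu-\xi_{l\beta}\,\partial_j\mu=\partial_j\tilde M^\perp_{l\beta}-\partial_l\tilde M^\perp_{j\beta}.
\]
The sum of the squares of the left sides is
\[
2|\nabla\mu|^2-2|\xi(\nabla\mu)|^2\ge|\nabla_{z'}\mu|^2+2\big(1-|\xi(e)|^2\big)|\partial_t\mu|^2.
\]
By \eqref{perp}, $\int_Z|\nabla_{z'}\mu|\le C\kappa Y$ in both cases, and $\int_Z|\nabla\mu|\le C\kappa Y$ in Case II.

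Choose smooth cutoffs $\chi(z')$ and $\psi(t)$ with values in $[0,1]$ and $j$-th derivatives bounded by $Cg^{-j}$, such that $\chi\psi=1$ on $Z_i$ and $\chi\psi=0$ outside $Z$. Convolution with $\nu$ changes $\chi\psi$ by at most $Cs/g\le C\kappa$. Hence
\[
\int\chi\psi\mu\ge Y-\Delta_s-C\kappa Y\ge Y/2.
\]
Let $\bar\mu(t):=\int\chi\mu\,dz'/\int\chi\,dz'$ and $b:=Y/\int\chi\,dz'$. Using \eqref{rough} and the Poincar\'e inequality in $z'$, we obtain
\begin{equation}\label{profile}
\int\psi\bar\mu\,dt\ge\frac b2,\qquad\int\psi|\bar\mu|\,dt\le Cb,\qquad\int_Z|\mu-\bar\mu|\le C_1\kappa Y.
\end{equation}

We claim that Case I holds and that $e^\perp$ does not satisfy $(a)$. There is a point $z_0$ with $|z_0|\le4\Lambda$ and $d(z_0)\ge1/\Lambda$: take the point in $(a)$ if $(a)$ holds, and $a+3he$ otherwise. Let $B_0:=B(z_0,1/(4\Lambda))$. In Case II we have $B_0\subset Z$, $\int_Z|\mu|\ge Y/2$, and $\int_Z|\mu-\mu_Z|\le C_1\kappa Y$ for the mean $\mu_Z$. In Case I with $(a)$, the ball $B_0$ contains the part of $Z$ where $|z'-z_0'|<1/(8\Lambda)$, and \eqref{profile} applies. In either situation, for small $\kappa$,
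\[
Y/C_1\le\int_{B_0}|\mu|\le2^k\int_{N(B_0,ks)}|M|\le2^k\pi.
\]
This contradicts \eqref{critical} for small $\kappa$ and proves the claim.

\textbf{Step 3}: We build a test function for the critical pair. Let $a$ and $h\in[1/\Lambda,\Lambda]$ be as in $(b)$. Note that $B(a,Kh)\subset B(0,R)$, that $\psi=0$ for $|t|\ge3\tau$, and that $3\tau\le h/2$. With $q:=2n+k$ define
\begin{gather*}
\zeta(z):=\Big(1-\frac{|z-a|^2}{K^2h^2}\Big)_+^q,\qquad
\Theta:=\int_{\Omega\cap\{t\ge3\tau\}}\zeta,\\
\Omega^+:=\Omega\cap B(a,Kh)\cap\{t>-3\tau\}.
\end{gather*}
Theorem \ref{density}, applied to $B(a,h/2)$, gives $h^n\le C\Theta$. By $(b)$ we have $t\le2h$ on $\Omega^+$, so $|\Omega^+|\le CK^{n-1}\Theta$. Also $\int_{\Omega^+}\zeta\le\Theta+C\tau(Kh)^{n-1}\le C\Theta$. Since $|\nabla^j\zeta|\le C(Kh)^{-j}\zeta^{1-j/q}$, H\"older's inequality yields
\begin{equation}\label{lateral}
h^j\int_{\Omega^+}|\nabla^j\zeta|\le CK^{-j+j(n-1)/q}\Theta\le CK^{-1/2}\Theta\qquad(1\le j\le k).
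\end{equation}

Let $G(t)$ solve $G^{(k)}=\gamma\psi\bar\mu$ with $G=0$ for $t\le-3\tau$. By \eqref{profile},
\[
|G^{(k-j)}(t)|\le Cbh^{j-1}\ \ (t\le2h,\ 1\le j\le k),\qquad|G^{(k-1)}(t)|\ge b/4\ \ (t\ge3\tau).
\]
Define
\[
w:=\lambda\zeta\,\big[\psi(t)(v-\tilde v)+G(t)\big],\qquad\Psi:=\lambda\zeta\psi,\qquad X:=\lambda b\Theta/h.
\]
Then $\lambda Y\le C_1X$. The function $\Psi$ takes values in $[0,1]$ and vanishes outside $B(0,R)$. It is $C_1$-Lipschitz, because $\lambda/g\le4/\tau$. We claim that, for large $K$ and then small $\kappa$,
\begin{gather}
X\le\frac8h\int_{\Omega\cap\{0<t\le2h\}}|\nabla^{k-1}w|,\qquad\|w\|_{W^{k-1,1}(\Omega)}\le C_1X,\label{w1}\\
\|\nabla^kw-\Psi M\|_{L^1(\Omega)}\le CK^{-1/2}X.\label{w2}
\end{gather}

For $t\ge3\tau$ we have $w=\lambda\zeta G$. So the integral in \eqref{w1} is at least $\lambda b\Theta(1/4-CK^{-1/2})$, by \eqref{lateral}. The second bound in \eqref{w1} follows from \eqref{rough}, from $|\nabla^j(\zeta\psi)|\le Cg^{-j}$ and from the bounds for $G$. To prove \eqref{w2}, we use the Leibniz rule:
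\begin{align*}
\lambda^{-1}|\nabla^kw-\Psi M|\le{}&\zeta\psi\,|\gamma\bar\mu e^{\otimes k}-\tilde M|+C\sum_{j=1}^k|\nabla^j(\zeta\psi)|\,|\nabla^{k-j}(v-\tilde v)|\\
&+C\sum_{j=1}^k|\nabla^j\zeta|\,|G^{(k-j)}|.
\end{align*}
The first two terms vanish outside $Z$. The first is at most $|\mu-\bar\mu|+C\kappa|\mu|+|\tilde M^\perp|$, so its integral is at most $C_1\kappa Y$. By \eqref{rough}, the integral of the second is at most $C\sum_j(s/g)^jY\le C\kappa Y$. By \eqref{lateral}, the integral of the third over $\Omega$ is at most $CK^{-1/2}b\Theta/h$. Since $\lambda Y\le C_1X$, \eqref{w2} holds for small $\kappa$.

\textbf{Step 4}: We sum over the critical pairs $\alpha=(x_\alpha,r_\alpha)$. Undo the scaling to obtain $w_\alpha$, $\Psi_\alpha$, $X_\alpha$ and a slab $\Sigma_\alpha$ between two parallel hyperplanes, of width $\theta_\alpha\ge r_\alpha/\Lambda$. Estimate \eqref{w2} is unchanged, and \eqref{w1} becomes
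\[
X_\alpha\le\frac{16}{\theta_\alpha}\int_{\Omega\cap\Sigma_\alpha}|\nabla^{k-1}w_\alpha|,\qquad\|w_\alpha\|_{W^{k-1,1}(\Omega)}\le C_1r_\alpha X_\alpha.
\]
Let $\delta$ be small. The finitely many scales $r>\delta$ contribute a bounded multiple of $\|M\|_1$ to the sum of \eqref{target}. The other critical pairs split into boundedly many classes, each satisfying the separation hypotheses of Lemma \ref{overlap} with this $\delta$ and with $A=C_1$. Fix a finite subset of one class, and put
\[
W_\alpha:=w_\alpha-\sum_\beta c_{\alpha\beta}w_\beta,\qquad\mathcal X:=\sum_\alpha X_\alpha<\infty.
\]
Lemma \ref{overlap}, \eqref{w2} and $r_\alpha\le\delta$ give
\[
\sum_\alpha\|W_\alpha\|_{W^{k,1}(\Omega)}\le C\|M\|_1+(CK^{-1/2}+C_1\delta)\mathcal X.
\]
Every $F\in W^{1,1}(\R^n)$ satisfies $\int_{\Sigma_\alpha}|F|\le\theta_\alpha\|\nabla F\|_1$, as one sees by integrating along lines normal to the slab. We apply this to $\nabla^{k-1}$ of an extension of $W_\alpha|_\Omega$, which exists with controlled norm because $\Omega$ is an extension domain. This gives
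\[
X_\alpha\le C\|W_\alpha\|_{W^{k,1}(\Omega)}+C_1\sum_\beta|c_{\alpha\beta}|\frac{r_\beta}{r_\alpha}X_\beta.
\]
Summing over $\alpha$, we arrive at
\[
\mathcal X\le C\|M\|_1+(CK^{-1/2}+C_1\delta)\mathcal X.
\]
The constant $C$ does not depend on $K$ or $\Lambda$. So we may fix $K$ with $CK^{-1/2}\le1/4$, and then $\delta$ with $C_1\delta\le1/4$. We get $\mathcal X\le2C\|M\|_1$. As \eqref{target} is at most $C_1X_\alpha$, the proof is complete.
\end{proof}

\subsection{Choice of the quasi-cubes}

Fix $K$ as in Proposition \ref{packing}. Let $O_r$ be the union of all balls of radius $r$ that miss $S$, and put $d_r(x):=\dist(x,O_r)$, with $d_r=\infty$ if $O_r=\emptyset$. The function $d_r$ is $1$-Lipschitz when finite, and nondecreasing in $r$.

\begin{lem}\label{caps}
There is $0<\eta\le1/8$ such that the following holds for all $0<c\le\eta$. Let $V_r(c)$ be the set of points $x$ with $d_r(x)\le2\eta r$ for which
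\[
d_{r/2}(x)\ge cr\qquad\text{or}\qquad B(x,cr)\subset\conv\big(S\cap B(x,\eta r)\big).
\]
Then $(V_r(c))$ is summable.
\end{lem}

\begin{proof}
We show that $x\in V_r(c)$ is $(K,2/c)$-admissible at scale $r$. Assume that $x=0$ and $r=1$. Either alternative gives $d(0)\le1$. There is a ball $B(z,1)$ missing $S$ with $|z|\le1+3\eta$. Consider a hyperplane $e^\perp$, where $|e|=1$ and $z\cdot e\ge0$, and let $z'$ be the projection of $z$ onto it. If $z\cdot e\le1-\eta$, then $d(z')\ge\eta$ and $(a)$ holds.

Otherwise $|z'|^2\le9\eta$. For $y\in S$, expanding $|y-z|^2\ge1$ gives
\[
2(z\cdot e)(y\cdot e)\le|y|^2+6\sqrt\eta\,|y|+8\eta,
\]
and hence
\begin{equation}\label{parab}
y\cdot e\le\tfrac34|y|^2+30\eta.
\end{equation}
We claim that some $a_0\in S$ has $a_0\cdot e\ge c/2$ and $|a_0|\le15\sqrt\eta$. This is clear in the second alternative. In the first, the ball $B(\frac{1+c}2e,\frac12)$ is at distance $c/2$ from the origin, so it contains a point $a_0\in S$. Then $a_0\cdot e\ge c/2$ and $|a_0|^2\le(1+c)\,a_0\cdot e$. Together with \eqref{parab}, this proves the claim.

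By \eqref{parab}, $y\cdot e\le H:=222\eta$ on $S\cap\overline B(a_0,\sqrt\eta)$. Choose $\eta$ so small that $2KH\le\sqrt\eta$. Let $a$ maximize $y\cdot e-|y-a_0|/K$ over this set, and put $h:=a\cdot e$. Then $c/2\le h\le H$ and $|a-a_0|\le KH$, so $B(a,Kh)\subset\overline B(a_0,\sqrt\eta)$. For $y\in S\cap B(a,Kh)$, maximality gives $y\cdot e\le h+|y-a|/K\le2h$. Thus $(b)$ holds.
\end{proof}

\begin{lem}\label{nonflat}
For dyadic $L\ge1/\eta$, the sets $F_r:=\{d_r\le r/(8L),\ d_{Lr}\ge r\}$ form a summable family.
\end{lem}

\begin{proof}
Let $r\le1/L$, $T_r:=\{d_r\le r/(4L)\}$ and $T_r':=\{d_{Lr}\le r/2\}$. For dyadic $\epsilon\le1/(16L)$ we have
\[
N(F_r,2\epsilon r)\subset T_r\setminus T_r',\qquad N(T_{Lr},\epsilon Lr)\subset T_r',\qquad T_r'\setminus T_r\subset V_{Lr}\big(1/(4L^2)\big).
\]
By the second inclusion and \eqref{compare}, $\int_{T_{Lr}}|M_{\epsilon Lr}|\le\int_{T_r'}|M_{\epsilon r}|$. Therefore
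\[
\int_{T_r\setminus T_r'}|M_{\epsilon r}|\le\int_{T_r}|M_{\epsilon r}|-\int_{T_{Lr}}|M_{\epsilon Lr}|+\int_{T_r'\setminus T_r}|M_{\epsilon r}|.
\]
On summing over $r$, the first two terms on the right telescope to at most $\log_2L\,\|M\|_1$. For small $\epsilon$ the sum of the last terms is at most $C\|M\|_1$, by Lemma \ref{caps} and \eqref{finer}.
\end{proof}

\begin{prop}\label{choice}
The parameters $\ell_0$, $\varepsilon$ and the points $b_Q$ of Section \ref{sec:whitney} can be chosen so that \eqref{goal} holds and
\begin{equation}\label{oscsum}
\sum_{Q\ \mathrm{small}}\omega_{\ell_Q}(v;2B_Q)\le C\|\nabla^kv\|_1\quad\text{for all }v\in W^{k,1}(\R^n).
\end{equation}
\end{prop}

\begin{proof}
We use the following consequence of Lemma \ref{osc} and \eqref{finer}. If $(G_r)$ is summable and $U_Q\subset G_{\ell_Q}\cap D_Q$ are open convex sets containing balls of radius $c\ell_Q$, then
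\begin{equation}\label{principle}
\sum_Q\omega_{\ell_Q}(v;U_Q)\le C\|\nabla^kv\|_1.
\end{equation}

Fix a dyadic $L\ge3A_0/\eta$ and put $\ell_0:=1/L$. Let $Q$ be small and write $\ell:=\ell_Q$. Call $Q$ \emph{flat} if $d_{L\ell}(x_Q)\le2A_0\ell$.

Suppose that $Q$ is flat. For $0<c\le1$ let $U_Q(c)$ be the set of points of $\conv(S\cap D_Q)$ at distance more than $c\ell$ from its boundary. This set is open and convex, and
\begin{equation}\label{hull}
U_Q(c)\subset V_{L\ell}(c/L),\qquad|(S\cap D_Q)\setminus U_Q(c)|\le C(n)\,c\,\ell^n.
\end{equation}
By Theorem \ref{density} there is $c_1>0$, independent of $Q$, such that we can choose
\[
b_Q\in S\cap B\big(a_Q,\ell/(64L)\big)\cap U_Q(2c_1).
\]
If $Q$ is not flat, put $b_Q:=a_Q$. Take $\varepsilon\le\min\{c_1/2,1/(128L),\varepsilon(n,c_0)\}$. Then $2B_Q\subset B(a_Q,\ell/(32L))$ for all small $Q$, and $2B_Q\subset U_Q(c_1)$ for flat $Q$.

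If $Q$ is not flat, then $d_{L\ell}\ge\ell$ on $D_Q$. So for every small $Q'\sim Q$ with $\ell_{Q'}\ge\ell$, including $Q'=Q$,
\begin{equation}\label{bigball}
2B_{Q'}\subset\hat B_{Q'}:=B\big(x_{Q'},d(x_{Q'})+\ell/(8L)\big)\subset F_\ell\cap D_Q.
\end{equation}
Now \eqref{oscsum} follows from \eqref{principle} and Lemmas \ref{caps} and \ref{nonflat}.

In \eqref{goal}, the pairs containing a cube that is not small contribute at most $C\|v\|_1$. So let $Q\sim Q'$ be small, with $\ell=\ell_Q\le\ell_{Q'}$. For an open convex $U\subset D_Q$ let $P_U\in\mathcal P$ realize $\omega_\ell(v;U)$. If $U$ contains at least half of the measure of $H_{Q'}$, then \eqref{remez} and \eqref{proj} give
\begin{equation}\label{link}
\ell^{-k}\|P_{Q'}v-P_U\|_{L^1(D_Q)}\le C\omega_{\ell_{Q'}}(v;2B_{Q'})+C\omega_\ell(v;U),
\end{equation}
and likewise with $Q$ in place of $Q'$.

If $Q$ is flat, we take $U=U_Q(c_2)$. By \eqref{hull}, a small $c_2\le c_1$ independent of $Q$ ensures that $U$ contains half of both $H_Q$ and $H_{Q'}$. If $Q$ is not flat, we use \eqref{link} for $Q$ with $U=\hat B_Q$ and for $Q'$ with $U=\hat B_{Q'}$. These two balls have a ball of radius $\ell/2$ in common, so
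\[
\ell^{-k}\|P_{\hat B_Q}-P_{\hat B_{Q'}}\|_{L^1(D_Q)}\le C\omega_\ell(v;\hat B_Q)+C\omega_\ell(v;\hat B_{Q'}).
\]
Summing with the help of \eqref{principle}--\eqref{bigball} and \eqref{oscsum}, we obtain \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Combine Lemma \ref{whitney} with Proposition \ref{choice}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We write the points of $\R^{n+m}$ as $(x,y)$. Let $\mathcal Y^p$ be the space of $w\in L^p(\R^{n+m})$ for which
\[
[w]_p:=\|\nabla_x^kw\|_{L^p}+\|\nabla_y^kw\|_{L^p}<\infty,
\]
with the norm $\|w\|_{L^p}+[w]_p$. For $|\alpha|=k$, let $T_{\alpha,l}$ be the Fourier multiplier on $\R^{n+m}$ with symbol $\xi^\alpha\xi_l^k/\sum_j\xi_j^{2k}$. This symbol is smooth away from the origin and homogeneous of degree zero. Hence $T_{\alpha,l}$ is bounded on $L^p$ for $1<p<\infty$ and extends to a continuous map $L^1\to L^{1,\infty}$ \cite[Chapters II and IV]{Stein}. For smooth functions with derivatives in $L^2$ we have $D^\alpha w=\sum_lT_{\alpha,l}\partial_l^kw$. By approximation,
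\begin{equation}\label{fubini}
\mathcal Y^p=W^{k,p}(\R^{n+m})\quad\text{with equivalent norms, for }1<p<\infty.
\end{equation}

For $w\in\mathcal Y^1$, let $\mathcal Dw$ be the tensor-valued measurable function with entries $\sum_lT_{\alpha,l}\partial_l^kw$. The last part of the next lemma is a form of a theorem of Calder\'on and Capri \cite{CC}.

\begin{lem}\label{weak}
Let $w\in\mathcal Y^1$. Then $\|\mathcal Dw\|_{L^{1,\infty}}\le C[w]_1$, and $\mathcal Dw=\nabla^kw$ a.e.\ on every open set where $w\in W^{k,1}_{loc}$. If $\mathcal Dw\in L^1$, then $w\in W^{k,1}(\R^{n+m})$.
\end{lem}

\begin{proof}
The first claim is the weak type bound. Let $\varphi_s$ be a mollifier on $\R^{n+m}$. Then $\nabla^k(\varphi_s*w)=\mathcal D(\varphi_s*w)\to\mathcal Dw$ in measure as $s\to0$, which gives the second claim. Suppose that $\mathcal Dw\in L^1$. The Riemann sums for $\varphi_s*w$ converge in $\mathcal Y^1$, and those for $\varphi_s*\mathcal Dw$ converge in $L^1$. Since $\mathcal D$ commutes with translations, $\nabla^k(\varphi_s*w)=\varphi_s*\mathcal Dw$. Let $s\to0$.
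\end{proof}

\begin{prop}\label{mixed}
Let $\Omega\subset\R^n$ and $\Omega'\subset\R^m$ be $W^{k,1}$-extension domains. Let $E$ be the operator for $\Omega$ given by Proposition \ref{choice}, acting in $x$. If $w\in\mathcal Y^1$ and $w=Ew$, then
\[
\int_{\R^n\times\Omega'}|\mathcal Dw|\le C\int_{\Omega\times\Omega'}|\mathcal Dw|+C\|w\|_{\mathcal Y^1}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1}: We reduce the claim to an estimate for $g_Q:=P_Qw$. This is a polynomial in $x$ with coefficients in $W^{k,1}(\R^m)$. By \eqref{proj},
\begin{equation}\label{ysum}
\sum_Q\|\nabla_y^kg_Q\|_{L^1(D_Q\times\R^m)}\le C[w]_1.
\end{equation}
On $Q\times\R^m$ we have $w-g_Q=\sum_{Q'\sim Q}\phi_{Q'}(g_{Q'}-g_Q)$. Interpolation in $y$ gives, with all norms taken in $L^1(Q\times\R^m)$,
\[
\|\nabla^k(w-g_Q)\|\le C\sum_{Q'\sim Q}\big(\ell_Q^{-k}\|g_{Q'}-g_Q\|+\|\nabla_y^k(g_{Q'}-g_Q)\|\big).
\]
By \eqref{goal} for $w(\cdot,y)$ and by \eqref{ysum}, the sum of these terms over $Q$ is at most $C\|w\|_{\mathcal Y^1}$. Since $|\partial\Omega|=0$, it remains to estimate $\sum_Q\|\nabla^kg_Q\|_{L^1(Q\times\Omega')}$ over the small cubes.

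\textbf{Step 2}: We localize $w-g_Q$ without overlap. Choose smooth $\Psi_Q:\R^n\to[0,1]$ with compact support in $2B_Q$, equal to $1$ on $B_Q$, and with $|\nabla^j\Psi_Q|\le C\ell_Q^{-j}$. Split the small cubes into boundedly many classes to which Lemma \ref{overlap} applies, with $r_Q=\varepsilon\ell_Q$ and $\delta\le\varepsilon$. It is enough to treat a finite subset $\mathcal F$ of one class, with constants independent of $\mathcal F$. For $Q\in\mathcal F$ and $v\in L^1(\R^n)$ define
\[
R_Qv:=\Psi_Q(v-P_Qv)-\sum_{Q'\in\mathcal F}c_{QQ'}\Psi_{Q'}(v-P_{Q'}v).
\]
By the definition of $H_Q$, we have $R_Qv=v-P_Qv$ in an open set containing $H_Q$ that does not depend on $v$. By \eqref{proj},
\[
\|\nabla^k(\Psi_Q(v-P_Qv))-\Psi_Q\nabla^kv\|_1+\ell_Q^{-k}\|\Psi_Q(v-P_Qv)\|_1\le C\omega_{\ell_Q}(v;2B_Q).
\]
Hence Lemma \ref{overlap}, \eqref{oscsum} and \eqref{proj} yield
\[
\sum_{Q\in\mathcal F}\big(\|\nabla^kR_Qv\|_1+\ell_Q^{-k}\|R_Qv\|_1\big)\le C\|\nabla^kv\|_1,\qquad
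\sum_{Q\in\mathcal F}\|R_Qv\|_1\le C\|v\|_1.
\]

For each $Q$, cover $\Omega'$ by balls $J$ of radius $\ell_Q$ centred in $\Omega'$, such that the balls $2J$ have bounded overlap. Let $\zeta_J(y)$ be a standard cutoff that equals $1$ on $J$ and is supported in $2J$. Apply the first estimate above to $w(\cdot,y)$ and the second to $\nabla_y^kw(\cdot,y)$. After interpolating in $y$, we get
\begin{equation}\label{local}
\sum_{Q\in\mathcal F}\sum_J[\zeta_JR_Qw]_1\le C\sum_{Q\in\mathcal F}\big([R_Qw]_1+\ell_Q^{-k}\|R_Qw\|_1\big)\le C[w]_1.
\end{equation}

\textbf{Step 3}: We estimate $\nabla^kg_Q$. Apply the Poincar\'e inequality on $J$ to the coefficients of $g_Q$. This gives a polynomial $\Pi$, of degree less than $k$ in $x$ and in $y$ separately, such that
\[
\|\nabla^k(g_Q-\Pi)\|_{L^1(D_Q\times J)}\le C\|\nabla_y^kg_Q\|_{L^1(D_Q\times J)}.
\]
The function $w-\zeta_JR_Qw$ lies in $\mathcal Y^1$ and equals $g_Q$ near $H_Q\times J$. By Lemma \ref{weak}, a.e.\ on $H:=H_Q\times(J\cap\Omega')$ we have
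\[
\nabla^k\Pi=\nabla^k(\Pi-g_Q)+\mathcal Dw-\mathcal D(\zeta_JR_Qw).
\]
By Theorem \ref{density}, $|H|\ge c\ell_Q^{n+m}$. So \eqref{remez} bounds $\|\nabla^k\Pi\|_{L^1(D_Q\times J)}$ by $C\|\nabla^k\Pi\|_{L^{1,\infty}(H)}$. Using the weak type bound, we conclude that
\[
\|\nabla^kg_Q\|_{L^1(Q\times J)}\le C\|\nabla_y^kg_Q\|_{L^1(D_Q\times J)}+C\int_H|\mathcal Dw|+C[\zeta_JR_Qw]_1.
\]
Sum over $J$ and $Q\in\mathcal F$, and use \eqref{ysum}, \eqref{local} and the bounded overlap of the sets $H_Q\subset\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega_1,\Omega_2$ be $W^{k,p}$-extension domains. Let $E_1,E_2$ be their operators from Section \ref{sec:whitney}, chosen as in Proposition \ref{choice} if $p=1$, and acting in $x$ and $y$ respectively. They are linear and bounded on $L^p$. Hence they commute with each other, as one checks on products $f(x)g(y)$, and each commutes with the derivatives in the other variable. For $u\in W^{k,p}(\Omega_1\times\Omega_2)$ put $w:=E_1E_2u$. Then $w$ extends $u$, and
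\[
\nabla_x^kw=E_2\nabla_x^kE_1u,\qquad\nabla_y^kw=E_1\nabla_y^kE_2u.
\]
By Lemma \ref{whitney}, $\|w\|_{\mathcal Y^p}\le C\|u\|_{W^{k,p}(\Omega_1\times\Omega_2)}$. If $p>1$, we are done by \eqref{fubini}.

If $p=1$, then $\mathcal Dw=\nabla^ku$ on $\Omega_1\times\Omega_2$. Apply Proposition \ref{mixed} to $\Omega=\Omega_1$, $\Omega'=\Omega_2$. Then exchange the variables and apply it to $\Omega=\Omega_2$, $\Omega'=\R^n$. This gives $\|\mathcal Dw\|_1\le C\|u\|_{W^{k,1}(\Omega_1\times\Omega_2)}$. By Lemma \ref{weak}, $w$ is the required extension.

The converse is essentially the argument of \cite{KZ}. Fix $\zeta\in C_c^\infty(\Omega_2)$ with $\int\zeta^2=1$. Given $u\in W^{k,p}(\Omega_1)$, let $w$ be an extension of $u(x)\zeta(y)$ with controlled norm. Then $\int w(\cdot,y)\zeta(y)\,dy$ is an extension of $u$ with controlled norm. The same applies to $\Omega_2$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{sec:counter}

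Let $f$ be a $C^1$ function on a planar domain with $|\nabla^2f|\le1$ in the weak sense. Define $\varrho_f(x,x')$ to be the largest of the three numbers
\[
|x-x'|,\quad|\nabla f(x)-\nabla f(x')|,\quad\big|f(x')-f(x)-\tfrac12(\nabla f(x)+\nabla f(x'))\cdot(x'-x)\big|^{1/2}.
\]
This is a metric. Indeed, the expression under the root is additive along $x,x',x''$ up to an error of at most $\varrho_f(x,x')\varrho_f(x',x'')$. If the segment $[x,x']$ lies in the domain, then $\varrho_f(x,x')=|x-x'|$.

\begin{lem}\label{criterion}
Let $\Omega\subset\R^2$ be a domain such that $\varrho_f(x,x')\le C|x-x'|$ for all such $f$ and all $x,x'\in\Omega$. Then $\Omega$ is a $W^{k,\infty}$-extension domain for every $k\ge2$.
\end{lem}

\begin{proof}
Let $|\nabla^kf|\le1$ in $\Omega$, fix $x\in\Omega$, and let $g$ be $f$ minus its Taylor polynomial of degree $k-1$ at $x$. By Whitney's extension theorem \cite[Chapter VI, Theorem 4]{Stein}, it suffices to show that $|\nabla^jg(x')|\le C|x-x'|^{k-j}$ for $j<k$ and $x'\in\Omega$.

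For $k=2$ this is the hypothesis. For $k\ge3$, the cases $j\ge1$ follow by induction, applied to the first derivatives of $f$. For $j=0$, let $t:=|g(x')|>0$, $r:=|x-x'|$ and $A\ge2$. Let $\zeta$ be a standard cutoff that equals $1$ on $B(x,Ar)$ and vanishes outside $B(x,2Ar)$. The function $t\zeta\sin(g/t)$ vanishes at $x$ together with its gradient. Applying the case $k=2$ to it, we get
\[
t\sin1\le Cr^2\big(t(Ar)^{-2}+(Ar)^{k-2}+(Ar)^{2k-2}/t\big).
\]
For a large fixed $A$ the first term is absorbed, and $t\le Cr^k$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $\Omega_2:=\{0<y_1<1,\ 0<y_2<y_1^2\}$. Any two of its points are joined in $\Omega_2$ by one horizontal and one vertical segment, so Lemma \ref{criterion} applies to it. We build $\Omega_1$ from finite networks of segments.

\textbf{Step 1}: We define the networks. Let $j_0$ be a large absolute integer, $q_j:=2(j+j_0)+1$, $s_0:=1$ and $s_j:=s_{j-1}/q_j$. Fix $N\ge3$. The only \emph{beam} of generation $2$ is $\{0\}\times[0,3]$. Let $\beta=\{c\}\times I$, with $I=[t_0,t_0+3s_{j-2}]$, be a beam of generation $j<N$. Its \emph{rungs} are the segments
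\[
[c-3s_j,c+3s_j]\times\{t\},\qquad t\in I\cap s_j\mathbb Z.
\]
Its \emph{children}, which are beams of generation $j+1$, are the segments
\[
\{c\pm\sigma_is_j\}\times I_i,\qquad I_i:=t_0+[2is_{j-1},(2i+3)s_{j-1}],\quad0\le i\le\tfrac32(q_{j-1}-1),
\]
where $\sigma_i=1$ for even $i$ and $\sigma_i=2$ for odd $i$. The intervals $I_i$ cover $I$. Consecutive ones overlap in an interval of length $s_{j-1}$, and the others are disjoint.

For a beam of generation $N$ put $\Gamma(\beta):=\beta$. Otherwise let $\Gamma(\beta)$ be the union of the rungs of $\beta$ and of the sets $\Gamma(\beta')$ for its children $\beta'$. Then $\Gamma(\beta)\subset[c-3s_j,c+3s_j]\times I$. Let $\Gamma_N:=\Gamma(\{0\}\times[0,3])$. This is a connected union of edges of the grid $s_N\mathbb Z^2$. Put $U_N:=\Gamma_N+(-s_N/10,s_N/10)^2$.

In Steps 2 and 3, $|\nabla^2f|\le1$ in $U_N$ and all constants are absolute.

\textbf{Step 2}: We show that each beam $\beta=\{c\}\times I$ of generation $j$ carries a function $f_\beta\in C^{1,1}(I)$ with
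\begin{gather*}
|f_\beta''|\le1+C_0\sum_{l\ge j}q_l^{-2}\le2,\\
|f_\beta(t)-f(c,t)|\le C_0s_j^2,\quad|f_\beta'(t)-\partial_2f(c,t)|\le C_0s_j\qquad(t\in I\cap s_j\mathbb Z).
\end{gather*}
Here $C_0$ is absolute, and $j_0$ is so large that $C_0\sum_lq_l^{-2}\le1$ and $q_l\ge C_0+100$ for all $l$.

For $j=N$ take $f_\beta:=f(c,\cdot)$. For $j<N$ write $s:=s_j$. Let $f_i^\pm$ be the functions of the two children over $I_i$, and let $p_i:=(f_i^++f_i^-)/2$. Along a rung, the first order terms in $f(c+\sigma_is,t)+f(c-\sigma_is,t)$ cancel. So at the heights of the rungs,
\[
|p_i-f(c,\cdot)|\le3s^2,\qquad|p_i'-\partial_2f(c,\cdot)|\le3s.
\]
On $[t_1,t_2]:=I_i\cap I_{i+1}$, the difference $g:=p_{i+1}-p_i$ has $|g''|\le4$. Hence $|g|\le Cs^2$ and $|g'|\le Cs$ there.

Let $\zeta:[t_1,t_2]\to[0,1]$ be smooth, equal to $0$ near $t_1$ and to $1$ near $t_2$, with $|\zeta^{(l)}|\le Cs_{j-1}^{-l}$. Put
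\[
h(t):=\int_{t_1}^t\big((t-t')\zeta''(t')-2\zeta'(t')\big)g(t')\,dt',
\]
so that $(\zeta g+h)''=\zeta g''$. We have $|h|+s_{j-1}|h'|\le Cs^2$. Near $t_2$, $h$ coincides with an affine function $h_0$, which obeys the same bound on $[t_1,t_2]$. Define $f_\beta:=p_i+\zeta g+h-\zeta h_0$ on $[t_1,t_2]$, and $f_\beta:=p_i$ on the part of $I_i$ outside the overlaps. The pieces fit together, and on the overlap
\[
f_\beta''=(1-\zeta)p_i''+\zeta p_{i+1}''-(\zeta h_0)'',\qquad|(\zeta h_0)''|\le Cq_j^{-2}.
\]
This completes the induction.

\textbf{Step 3}: We show that $\varrho_f(x,x')\le C|x-x'|$ on $U_N$. Consider two consecutive rungs of $\beta$, at heights $t,t+s\in I_i$. The function $F:=(f_i^+-f_i^-)/(2\sigma_is)$ satisfies $|F-\partial_1f(c,\cdot)|\le Cs$ at both heights. Moreover $|F'(t)|\le2$, because $\partial_2f$ is $1$-Lipschitz along the rung, and $|F''|\le2/s$. Thus $|\partial_1f(c,t+s)-\partial_1f(c,t)|\le Cs$. Together with Step 2, this gives
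\[
\varrho_f\big((c,t),(c,t+s)\big)\le Cs.
\]
Climbing through the generations, we see that each point of $\Gamma(\beta)$ is within $\varrho_f$-distance $C\sum_{l\ge j}s_l\le Cs_j$ of the centre of a rung of $\beta$. Therefore
\begin{equation}\label{coarse}
\varrho_f(x,x')\le C(|x-x'|+s_j)\qquad\text{for }x,x'\in\Gamma(\beta).
\end{equation}

Suppose that $x,x'\in\Gamma(\beta)$, $j<N$ and $|x-x'|<s_j/2$. The sets $\Gamma(\beta')$ of distinct children are at least $s_j/2$ apart. So either both points lie on one rung, or both lie in one $\Gamma(\beta')$, or, say, $x'\in\Gamma(\beta')$ while $x\notin\Gamma(\beta')$ lies on a rung that crosses $\beta'$. In the last case slide $x$ along the rung until it reaches $\Gamma(\beta')$. The horizontal distance to $x'$ decreases by the length of the slide, since at this height $\Gamma(\beta')$ has its full width.

We repeat this until the two points lie on one segment of $\Gamma_N$, or their distance is at least $s_j/2$ and \eqref{coarse} applies. The total length of the slides is at most $|x-x'|$. This proves the claim on $\Gamma_N$. Two points of $U_N$ at distance less than $s_N/10$ are joined in $U_N$ by a horizontal and a vertical segment. Points further apart can first be moved to $\Gamma_N$. So the claim holds on $U_N$.

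\textbf{Step 4}: Let $L_N$ be the length of a shortest curve in $\Gamma_N$ from the bottom rung to $(0,3)$. We show that $L_N\to\infty$.

Let $\mathcal C_j$ be the set of abscissas of the beams of generation $j$, and $\mathcal N_j$ its closed $3s_j$-neighbourhood. These neighbourhoods decrease with $j$. By induction, distinct points of $\mathcal C_{j+1}$ are at least $s_j$ apart, and distinct beams of one generation with the same abscissa are disjoint. Hence a curve in $\Gamma_N\cap\{|x_1-c'|\le s_j/2\}$, where $c'\in\mathcal C_{j+1}$, changes its height by at most $3s_{j-1}$.

An arc in $\Gamma_N$ whose height changes by $4s_{j-1}$ meets $\Gamma(\beta')$ for some beam $\beta'$ of generation $j+1$, and must leave the corresponding strip. So it has length at least $s_j/4$ over $\mathcal N_j\setminus\mathcal N_{j+1}$. Our curve contains at least $1/(2s_{j-1})$ nonoverlapping arcs of this kind. The sets $\mathcal N_j\setminus\mathcal N_{j+1}$ are disjoint, so
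\[
L_N\ge\sum_{j=2}^{N-1}\frac1{8q_j}\longrightarrow\infty.
\]

At each grid vertex of $\Gamma_N$, let $g_N$ be the distance within $\Gamma_N$ from the bottom rung. Interpolate smoothly along the edges, keeping $g_N$ constant within distance $s_N/5$ of the vertices, and extend it constantly across the edges. This gives $g_N\in C^\infty(U_N)$ with bounded derivatives of each order, $|\nabla g_N|\le2$, $g_N(0,3)=L_N$, and $g_N=0$ on the part of $U_N$ around the bottom rung.

\textbf{Step 5}: We assemble the domain. With $x^N:=(2^{-N},0)$ and $0<r_N\le2^{-N}/100$ to be chosen, let
\[
\Omega_1:=\big((0,1)\times(-1,0)\big)\cup\bigcup_{N\ge3}(x^N+r_NU_N).
\]
The estimate of Step 3 is scale invariant, so it holds in each copy of $U_N$. Suppose that $x$ lies in one copy above the square and $x'$ lies outside that copy. Then $x_2\le|x-x'|$, and the points just below $(x_1,0)$ belong both to the copy and to the convex square. So the triangle inequality gives $\varrho_f(x,x')\le C|x-x'|$ on all of $\Omega_1$. By Lemma \ref{criterion}, $\Omega_1$ is a $W^{k,\infty}$-extension domain for all $k\ge2$.

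Fix a smooth $\zeta$ with $0\le\zeta\le1$, $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For $k\ge2$ define
\[
u_N(x,y):=r_N\,g_N\Big(\frac{x-x^N}{r_N}\Big)\,\zeta\big(r_N^{-2/3}y_1\big)\,y_2^{k-1}
\]
when $x$ is in the $N$-th copy, and $u_N:=0$ elsewhere in $\Omega_1\times\Omega_2$. This function is smooth, and $y_2\le4r_N^{4/3}$ on its support. A derivative of order $a$ in $y_1$, $b\le k-1$ in $y_2$ and $c$ in $x$, with $a+b+c\le k$, is bounded by
\[
C(N,k)\,r_N^{(k-a-b-c)+(a+k-1-b)/3}.
\]
The exponent is at least $1/3$ unless $(a,b,c)=(0,k-1,1)$, and in that case the derivative is bounded by $2(k-1)!$. Choose $r_N$ so that $C(N,k)r_N^{1/3}\le1$ for all $k\le N$. Then $\|u_N\|_{W^{k,\infty}(\Omega_1\times\Omega_2)}\le C(k)$ for $N\ge k$.

If $\Omega_1\times\Omega_2$ were a $W^{k,\infty}$-extension domain, the functions $\partial_{y_2}^{k-1}u_N$ would be uniformly Lipschitz for the Euclidean distance. But for fixed $y\in\Omega_2$ with $y_1<r_N^{2/3}$, their values at $x^N$ and $x^N+(0,3r_N)$ differ by $(k-1)!\,r_NL_N$. This contradicts $L_N\to\infty$.
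\end{proof}

\end{document}
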